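# Rough isometries between independent random sets: every dimension and the sharp constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two independent Poisson processes of equal intensity in $\mathbb R^d$ are almost isometric. For every $d\ge1$ and every $K>1$, almost surely a $K$-bi-Lipschitz homeomorphism carries one to within bounded Hausdorff distance of the other. This fails for $K=1$. For unequal intensities, and for Bernoulli subsets of $\mathbb Z^d$, we find the exact threshold for $K$. We also prove that independent infinite clusters of supercritical percolation on $\mathbb Z^d$ are roughly isometric in the induced metric. Both results follow from one matching theorem, which also gives Lipschitz embeddings of random words in every dimension.

## 1. Introduction

Grimmett, Liggett and Richthammer [GLR] asked whether a random binary word can be embedded with bounded gaps in an independent one. They showed that gaps of length at most two do not suffice. This is an instance of a broader question [Gr]: can two independent random structures be matched with bounded distortion, although each contains arbitrarily large irregularities?

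The geometric form of the question concerns rough isometries. A map $f:X\to Y$ between subsets of $\mathbb R^d$ is a *$(K,a)$-rough isometry* if
$$K^{-1}|x-x'|-a\le|f(x)-f(x')|\le K|x-x'|+a$$
and every point of $Y$ is within distance $a$ of $f(X)$. Abért asked whether independent infinite percolation clusters in a Cayley graph are roughly isometric. He and Szegedy also posed the question for independent random subsets; see [Pe, LYZ].

**Previous results.**

- Basu and Sly [BS] and Gács [Ga] solved the problem of [GLR] for large gaps.
- Following quantitative work of Peled [Pe], Basu and Sly proved that independent Poisson processes on $\mathbb R$ are roughly isometric for sufficiently large $K$ and $a$.
- Basu, Sidoravicius and Sly [BSS] proved the embedding theorem in $\mathbb Z^2$ and remarked that their argument extends to $d>2$. They wrote that rough isometry in $\mathbb R^d$, for large constants, "requires more work", and announced it as work in preparation. I know of no published proof. The introduction of [LYZ] attributes this case to [BSS], but the arXiv text of [BSS] explicitly defers it.
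- Li, Yu and Zheng [LYZ] proved that independent Bernoulli subsets of a product of two regular trees are not roughly isometric.

**New results.** A *random set of rate $I\in(0,\infty)$* is either a Poisson process of intensity $I$ in $\mathbb R^d$, or a Bernoulli subset of $\mathbb Z^d$ of density $1-e^{-I}$.

**Theorem 1.** *Let $d\ge1$. Let $X,Y$ be independent random sets of rates $I_X,I_Y$, and put $\kappa=\max(I_X/I_Y,\,I_Y/I_X)^{1/d}$.*

*(a) For every $K>\kappa$ there is $a<\infty$ such that, almost surely, some $K$-bi-Lipschitz homeomorphism of $\mathbb R^d$ carries $X$ to within Hausdorff distance $a$ of $Y$. In particular, $X$ and $Y$ are $(K,2a)$-roughly isometric.*

*(b) If $K=1$ or $1\le K<\kappa$, then almost surely they are not $(K,a)$-roughly isometric for any $a$.*

The sharp constant is new even for $d=1$. The next theorem answers Abért's question about clusters for $\mathbb Z^d$ with the induced metric.

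**Theorem 2.** *Let $d\ge2$. Let $\mathcal C_X,\mathcal C_Y$ be the infinite clusters of independent bond percolations on $\mathbb Z^d$ with parameters in $(p_c,1)$. There are $K,a<\infty$ such that, almost surely, some $K$-bi-Lipschitz homeomorphism of $\mathbb R^d$ carries $\mathcal C_X$ to within Hausdorff distance $a$ of $\mathcal C_Y$.*

The same method gives the embedding theorems of [BS, Ga, BSS], with one proof for all $d$.

**Theorem 3.** *Let $X,Y$ be independent i.i.d. fields on $\mathbb Z^d$ with values in a finite alphabet, every letter having positive probability in both. There is a constant $K'$ such that almost surely some $K'$-bi-Lipschitz injection $\psi:\mathbb Z^d\to\mathbb Z^d$ satisfies $Y_{\psi(v)}=X_v$ for all $v$. For $d=1$, $\psi$ is increasing.*

We do not decide the endpoint $K=\kappa>1$ in Theorem 1, or the version of Theorem 2 for the intrinsic graph metric.

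**Method.** A hole becomes exponentially more likely when it is shrunk by any factor $M>1$. We build a map that is a dilation by $1/M$ near the holes of $X$, and whose inverse is a dilation by $1/M$ near the remaining holes of $Y$. Each hole is translated until it finds a partner. To reach the sharp constant, the number of translations available at each scale must cancel almost all the entropy of that scale.

From [BS] we take doubly exponential scales, the idea of measuring a defect by its probability of being matched, and the gain from repeated trials. As in [Ga], a shortage of partners is treated as a new defect. Unlike [BS, BSS], we do not partition space into random blocks. We prescribe the map only near defects and extend it by Kirszbraun's theorem. Our matching theorem needs only a tail exponent $\beta>1$, whereas the corresponding exponent in [BS] is taken to be $60000$.

## 2. The matching theorem

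Write $N(S,r)$ for the closed $r$-neighbourhood of $S$, and $Q_z=z+[0,1)^d$. Let $X_z,Y_z$ ($z\in\mathbb Z^d$) be independent random elements, each consisting of one or more independent coordinates. Fix a finite set $\mathcal A$ of labels. A *pattern* is a finite nonempty subset of $\mathbb Z^d$ with a label on each site.

We assume the following, and also the same statements with $X$ and $Y$ exchanged.

**(H1)** Certain sites are *$X$-flaws*. Whether $z$ is one is determined by $X$ in $N(z,L/10)$. For every finite $S$,
$$\mathbb P(\text{all sites of }S\text{ are }X\text{-flaws})\le e^{-\beta w_X|S|}.$$

**(H2)** For each pattern $C$ we are given an event $E^Y(C)$, determined by $Y$ in $N(C/M,L/2)$, with $\mathbb P(E^Y(C))\ge e^{-w_X|C|}$.

**(H3)** For each pattern $C$ and site $y$ we are given an event $J^Y_y(C)$ of probability at most $L^{-2d}$. It is determined by those coordinates of $Y$ in $N(y,L/10)$ that $E^Y(C)$ does not use.

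We say that $Y$ *accepts* $C$ if $E^Y(C)$ occurs and no $J_y^Y(C)$ with $y\in N(C/M,3L/2)$ occurs. The events $J$ are needed only for Theorem 2. In the other applications they are empty.

An *island* is a maximal set of flaws of one field that is connected by steps of length at most $10ML$.

**Theorem 4.** *For $d\ge1$, $\beta>1$ and finite $\mathcal A$, every sufficiently large $A$ has the following property. Let $K>M>1$, and put*
$$H=\max\{K,(M-1)^{-1},(K-M)^{-1}\},\qquad L=H^A.$$
*Assume (H1)–(H3) with $w_X,w_Y\ge A\log L$. Then almost surely all islands are finite, and for every labelling of the flaws there are a $K$-bi-Lipschitz homeomorphism $\phi$ of $\mathbb R^d$ and a family of "pinned" islands such that:*

*(a) For every pinned $X$-island $C$ there is $t\in\mathbb Z^d$ such that $Y$ accepts $C+t$ and $\phi(x)=(x+t)/M$ on $N(C,3ML)$.*

*(b) Every $X$-flaw lies in a pinned island, or within distance $L$ of $\phi^{-1}(C')$ for some pinned $Y$-island $C'$.*

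*The same holds with $X,Y$ exchanged and $\phi,\phi^{-1}$ exchanged. For $d=1$, $\phi$ is increasing.*

Sections 3–5 prove Theorem 4. Every definition or statement made for one field is also made for the other.

## 3. Shapes and their total weight

### Parameters

Put $b=(1+\beta)/2$. Fix an integer $n\ge30d$ with
$$(1-1/n)\beta>b,\qquad b(n-13)\ge n+11.$$
Define
$$\lambda_0=L^{1/n^2},\qquad \lambda_{k+1}=\lambda_k^{1+1/n},\qquad L_k=\lambda_k^{n^2},\qquad \delta_k=\lambda_k^{-10dn}.$$
In the step from $k$ to $k+1$ we abbreviate
$$\lambda=\lambda_k,\qquad u=d\log\lambda,\qquad g=(n-13)u,$$
$$\ell_1=L_k\lambda,\qquad \ell_i=L_k\lambda^{n-10+i}\quad(2\le i\le10).$$
Thus $L_0=L$, $\ell_{10}=L_{k+1}=L_k\lambda^n$, and $\delta_{k+1}=\delta_k\lambda^{-10d}$.

The letter $c$ denotes varying quantities bounded by $(H\log\lambda)^{O(1)}$, where the exponent depends only on $d,\beta,|\mathcal A|$. Since $H\ge2$ and $\log\lambda_k\ge(1+1/n)^k$, this includes fixed constants, $2^k$, $n^k$ and $g$. For large $A$, each of the finitely many such expressions below is at most $\lambda^{1/10}$, uniformly in $k$ and $H$.

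### Shapes

A *mark* consists of a position in $\mathbb Z^d$ and a type in $\{0,1,2,\dots\}$. Distances and translations refer to positions. A set of marks is *$k$-connected* if it is connected by steps of length at most $10ML_k$.

Fix one of the fields, and let $w$ be its parameter $w_X$ or $w_Y$. We define its *$k$-shapes* and their *costs* $h_k$ recursively. These are deterministic and translation invariant. A $k$-shape is *light* if $h_k\le(n-12)u$, and *small* if $h_k\le\lambda^{1/2}$. Light shapes are small.

A $0$-shape is a finite nonempty $0$-connected set $C$ of marks of type $0$. Its cost is $h_0(C)=w|C|$.

Let $D$ be a finite nonempty $(k+1)$-connected set of marks of types at most $k+1$. Its *parts* are the $k$-connected components of its set of marks of types at most $k$. We call $D$ a $(k+1)$-shape if all its parts are $k$-shapes and $D$ is not itself a light $k$-shape. Its cost is
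$$h_{k+1}(D)=\begin{cases}h_k(D)-g&\text{if $D$ is a $k$-shape,}\\ \sum_{\text{parts }C}h_k(C)+\#\{\text{marks of type }k+1\}&\text{otherwise.}\end{cases}$$
In the first case $h_{k+1}(D)>u$ and $h_{k+1}(D)\ge h_k(D)/n$. By induction, every $k$-shape satisfies
$$|C|\le n^kh_k(C).\tag{1}$$
In particular, small $k$-shapes have diameter at most $\ell_1$.

Put $p_0=e^{-(1-1/n)\beta w}$, and $p_j=\exp(-\lambda_{j-1}^{1/2})$ for $j\ge1$. Let $p(C)$ be the product of $p_j$ over the marks of $C$, where $j$ is the type of the mark. Define
$$W_k(C)=p(C)\exp\big(bh_k(C)+2^{-k}|C|\big).$$

**Lemma 5.** *The sum of $W_k(C)$ over all $k$-shapes meeting a given ball of radius $L_k$ is at most $\delta_k$.*

*Proof.* We use a standard bound from cluster expansions; compare [KP]. Suppose the vertices of a countable graph have weights $v\ge0$ and sizes $\alpha\ge0$ with
$$\sum_{C'\sim C}v(C')e^{\alpha(C')}\le\alpha(C)\quad\text{for all }C.$$
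Give a set of vertices the product of their weights. Then the finite connected sets containing $C$ have total weight at most $v(C)e^{\alpha(C)}$. Indeed, let $T_j(C)$ be the contribution of sets with at most $j$ vertices. Deleting $C$ gives
$$T_j(C)\le v(C)\prod_{C'\sim C}(1+T_{j-1}(C')),$$
and the bound follows by induction on $j$.

For $k=0$, apply this to single marks, with $\alpha=1$ and $v=p_0e^{bw+1}$. Since $w\ge A\log L$ and $(1-1/n)\beta>b$, we have $cL^dv\le\delta_0$ for large $A$. This gives both the hypothesis of the bound and the lemma.

Now assume the lemma for $k$. A *piece* is a $k$-shape or a single mark of type $k+1$; give the latter the cost $h_k=1$. Two pieces are adjacent if their distance is at most $10ML_{k+1}$. Put
$$v(C)=W_k(C)e^{-2^{-k-1}|C|}.$$
By the induction hypothesis and the smallness of $p_{k+1}$, the pieces meeting a ball of radius $10ML_{k+1}$ have total $W_k$-weight at most
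$$\tau:=c\lambda^{dn}\delta_k\le2^{-k-1}.$$
So the bound above applies with $\alpha(C)=\tau|C|$.

There are three kinds of $(k+1)$-shape meeting a given ball of radius $L_{k+1}$.

*Shapes with at least two pieces.* Here $W_{k+1}$ is the product of the weights $v$ of the parts and of the marks of type $k+1$. By convexity,
$$v(C)(e^{\tau|C|}-1)\le2^{k+1}\tau W_k(C).$$
Summing over a piece $C$ that meets the ball gives at most $2^{k+1}\tau^2\le c\lambda^{-18dn}$.

*Single marks of type $k+1$.* These contribute at most $(3L_{k+1})^de^{b+1}\exp(-\lambda^{1/2})$.

*Single $k$-shapes.* These contribute at most
$$\tau e^{-bg}\le c\lambda^{dn}\delta_k\lambda^{-d(n+11)}=c\,\delta_k\lambda^{-11d}.$$

Each of the three contributions is at most $\delta_{k+1}/3$. ∎

## 4. Random marks and keys

We now define, for each field, which marks are *present* and which are *$k$-live*. All $k$-live marks are present and have type at most $k$. A *$k$-island* is a $k$-connected component of the set of $k$-live marks.

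A shape is *labelled* if its marks of type $0$ carry labels. For each labelled $k$-shape $C$ of $X$ we also define an event $E_k^Y(C)$, its *key*. We omit the superscript when it is clear. Put
$$F_k(C)=N(C/M,2L_k),\qquad\gamma_k=1+(1-2^{-k-1})/n.$$
The construction will have the following properties.

**(A$_k$)** Whether a mark at $z$ is $k$-live is determined by its field in $N(z,L_k/10)$.

**(B$_k$)** Almost surely every $k$-island is a $k$-shape. A given ball of radius $L_k$ contains a $k$-live mark with probability at most $\delta_k$.

**(C$_k$)** The key $E_k(C)$ is determined by $Y$ in $F_k(C)$, is contained in the event $G_k(C)$ defined next, and satisfies $\mathbb P(E_k(C))\ge e^{-\gamma_kh_k(C)}$.

### Two tools

Conditioning on a rare key could make defects likely just outside the region that the key controls. The event $G_k(C)$ prevents this.

Partition $\mathbb Z^d$ into cubes of side $\lfloor L_k/(10d)\rfloor$, called *$k$-tiles*. Let $V_k(P)$ be the event that the tile $P$ contains a $k$-live $Y$-mark. Let $G_k(C)$ be the event that
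$$\mathbb P\big(V_k(P)\mid Y\text{ in }F_k(C)\big)\le\sqrt{\delta_k}\quad\text{for every $k$-tile }P\not\subset N(C/M,L_k).\tag{2}$$
Conditional probabilities are defined by integrating out the other variables. Given (A$_k$) and (B$_k$), the failure of (2) at a particular tile $P$ has three properties:

- It has probability at most $\sqrt{\delta_k}$, by Markov's inequality.
- It is determined by $Y$ in $N(P,L_k/10)\cap F_k(C)$, a set at distance at least $0.8L_k$ from $C/M$.
- It is impossible unless $P$ meets $N(C/M,3L_k)$.

We also use the following form of the Lovász local lemma [AS, Lemma 5.1.1]. Suppose that $q$ events are functions of independent variables, that each has probability at most $p\le1/4$, and that each shares variables with at most $1/(4p)$ others. Then
$$\mathbb P(\text{none occurs})\ge(1-2p)^q\ge e^{-4pq}.\tag{3}$$

### Level zero

The present marks of type $0$ are the flaws, and these are the $0$-live marks. Property (A$_0$) is part of (H1).

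A $0$-shape $C$ is present with probability at most $p(C)\le W_0(C)$. By Lemma 5 and Borel–Cantelli, almost surely only finitely many present $0$-shapes meet any ball. So all islands are finite, and (B$_0$) follows.

Let $E_0(C)$ be the event that $Y$ accepts $C$ and $G_0(C)$ holds. We must avoid the failures of (2) and the relevant events $J_y(C)$. These are jointly independent of $E^Y(C)$. Group the $J_y(C)$ by tile; each union has probability at most $L^{-d}\le\sqrt{\delta_0}$. There are then at most $c|C|$ events to avoid, each sharing variables with at most $c$ others. By (3),
$$\mathbb P(E_0(C))\ge e^{-w_X|C|-|C|/\lambda_0}\ge e^{-\gamma_0h_0(C)}.$$
This proves (C$_0$).

### Marks of type $k+1$

Assume the construction is complete through level $k$ for both fields. Define the set of shifts
$$S_k=\{s\in\lceil2\ell_1\rceil\mathbb Z^d:|s|\le\ell_2\},\qquad\text{so that}\qquad |S_k|\ge e^{(n-10)u}.$$
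If $C$ is small, the sets $F_k(C+s)$, $s\in S_k$, are disjoint. The corresponding keys are therefore independent.

A $Y$-mark of type $k+1$ is present at $z$ if $z\in\lceil\ell_3\rceil\mathbb Z^d$ and the following holds:

> For some light labelled $k$-shape $C$ of $X$ with a mark at the origin, none of the keys $E_k(C+\lfloor Mz\rfloor+s)$, $s\in S_k$, occurs.

This event is determined by $Y$ in $N(z,2\ell_2)$. Hence marks of type $k+1$ are present independently of each other.

By (1), a light shape has at most $c$ marks, so there are at most $e^c$ choices of $C$. Each key has probability at least $e^{-(n-11)u}$, by (C$_k$). A given mark of type $k+1$ is thus present with probability at most
$$\exp(c-e^u)\le e^{-\lambda/2}.\tag{4}$$

For any events, $\mathbb P(\bigcap_jA_j)\le\prod_j\mathbb P(A_j)^{a_j}$ whenever $a_j\ge0$ and $\sum a_j\le1$. Group marks by type, and take $a_0=1-1/n$ and $a_j=2^{-j}/n$. With (H1) and (4), this gives
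$$\mathbb P(\text{all marks of $D$ are present})\le p(D)\tag{5}$$
for every finite set $D$ of marks of types at most $k+1$.

### Live marks at level $k+1$

*Discard* a $k$-island if it is a light $k$-shape and its $\ell_9$-neighbourhood contains no other $k$-live mark and no present mark of type $k+1$ of the same field. The $(k+1)$-live marks are the undiscarded $k$-live marks together with the present marks of type $k+1$.

Light shapes have diameter at most $\ell_1$. So liveness is determined within distance $3\ell_9$, which proves (A$_{k+1}$).

A $(k+1)$-island cannot be a single light $k$-island. Such a $k$-island survives only because another mark lies within distance $\ell_9$. That mark is then also $(k+1)$-live and belongs to the same $(k+1)$-island. Hence every finite $(k+1)$-island is a $(k+1)$-shape.

An infinite $(k+1)$-island would contain infinitely many $(k+1)$-shapes through a common mark: take finite connected unions of at least two of its $k$-islands and marks of type $k+1$. Lemma 5, (5) and Borel–Cantelli exclude this. Lemma 5 and (5) then give the probability bound in (B$_{k+1}$).

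### Keys at level $k+1$

Let $D$ be a labelled $(k+1)$-shape of $X$, with parts $C_1,\dots,C_q$, where $q\ge0$. If $D$ is a small $k$-shape, its *allowed shifts* are the elements of $S_k$. Otherwise the only allowed shift is $0$.

For an allowed shift $s$, let $E_{k+1}(D;s)$ be the event that all of the following hold:

1. Every key $E_k(C_i+s)$ occurs.
2. Every $k$-live $Y$-mark in $N(D/M,L_{k+1})$ is within distance $L_k$ of some $(C_i+s)/M$.
3. Every present $Y$-mark of type $k+1$ in $N(D/M,L_{k+1})$ is within distance $\ell_3$ of $D/M$.
4. $G_{k+1}(D)$ occurs.

Let $E_{k+1}(D)$ be the union of these events over the allowed shifts. It is determined by $Y$ in $F_{k+1}(D)$. We claim that
$$\mathbb P(E_{k+1}(D;s))\ge e^{-|D|/\lambda}\prod_i\mathbb P(E_k(C_i+s)).\tag{6}$$

The sets $F_k(C_i+s)$ are more than $6L_k$ apart, so the events in condition 1 are independent. Fix values of $Y$ on the union $F$ of these sets for which condition 1 holds. The remaining variables are independent. To obtain conditions 2–4 it suffices to avoid three families of events.

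- The events $V_k(P)$, for $k$-tiles $P$ that meet $N(D/M,L_{k+1})$ and are contained in no $N((C_i+s)/M,L_k)$. Each uses variables from at most one $F_k(C_i+s)$. By (2), or by (B$_k$) if it uses none, its conditional probability is at most $\sqrt{\delta_k}$.
- The presence of a mark that violates condition 3. These events use no variables in $F$ and satisfy (4).
- The failures of (2) for $D$ at level $k+1$. These use no variables in $F$ and have probability at most $\sqrt{\delta_{k+1}}$.

There are at most $c\lambda^{dn}|D|$ such events. Each shares variables with at most $c\lambda^{dn}$ others and has conditional probability at most $\lambda^{-5dn}$. So (3) proves (6).

We deduce the probability bound in (C$_{k+1}$) in three cases. Note that $\gamma_{k+1}-\gamma_k-n^k/\lambda\ge1/c$.

*If $D$ is not a $k$-shape,* then $|D|\le n^kh_{k+1}(D)$, and the bound follows directly from (6).

*If $D$ is a $k$-shape that is not small,* put $h=h_k(D)>\lambda^{1/2}$. Since $g\le c$, we have $(\gamma_k+n^k/\lambda)h\le\gamma_{k+1}(h-g)$. Again (6) suffices.

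*If $D$ is a small $k$-shape,* put $h=h_k(D)$ and
$$\sigma=\sum_{s\in S_k}\mathbb P(E_k(D+s))\ge|S_k|e^{-\gamma_kh}.$$
Let $Z$ count the shifts $s$ for which $E_{k+1}(D;s)$ occurs. By (1) and (6), $\mathbb EZ\ge\sigma/2$. The events $E_k(D+s)$ are independent, so $\mathbb EZ^2\le\sigma+\sigma^2$. By Cauchy–Schwarz,
$$\mathbb P(Z>0)\ge\tfrac18\min(\sigma,1)\ge e^{-\gamma_{k+1}(h-g)}.$$
The last inequality uses $h-g>u\ge\log8$ and $|S_k|\ge8e^{\gamma_kg}$.

This completes the induction.

## 5. Construction of the map

### Local modification

For $0\le\theta<1$, let $\Phi(\theta)$ be the set of bijections of $\mathbb R^d$ such that the difference $(\Delta x,\Delta y)$ of any two points of the graph satisfies
$$|\Delta x-\Delta y|\le\theta|\Delta x+\Delta y|.\tag{7}$$
This class is closed under inversion. Its members are $\frac{1+\theta}{1-\theta}$-bi-Lipschitz and satisfy $\langle\Delta x,\Delta y\rangle\ge0$. In particular, they are increasing when $d=1$. Put
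$$\theta_-=\frac{M-1}{M+1},\qquad\theta_+=\frac{K-1}{K+1},\qquad\theta_k=\theta_-+\sum_{j\ge k}\frac{72K}{\lambda_j}.$$
For large $A$ we have $\theta_0\le\theta_+$.

**Lemma 6.** *Let $\phi\in\Phi(\theta)$, where $\theta\ge\theta_-$ and $\theta':=\theta+24K/\lambda\le\theta_+$. Suppose the open balls $B(x_i,\lambda r)$ are disjoint. Let $T_i(x)=\mu_ix+t_i$, with $\mu_i\in\{M,1/M\}$ and $|T_i(x_i)-\phi(x_i)|\le r$.*

*Then some $\phi'\in\Phi(\theta')$ equals $T_i$ on each $N(x_i,r)$ and equals $\phi$ outside the balls $B(x_i,\lambda r)$. The maps $\phi,\phi'$ differ by at most $2K^2\lambda r$, and so do their inverses.*

*Proof.* Define $\phi'$ as stated on the prescribed sets. There it differs from $\phi$ by at most $3Kr$. Inequality (7) holds for two points in the same inner ball, and for two points outside all the outer balls.

For any other pair, $|\Delta x|\ge(\lambda-1)r$. The new difference $\Delta y'$ is within $6Kr$ of the old difference $\Delta y$. Since $|\Delta x+\Delta y|\ge|\Delta x|$, we get $|\Delta x+\Delta y'|\ge\lambda r/2$. Hence
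$$|\Delta x-\Delta y'|\le\theta|\Delta x+\Delta y'|+12Kr\le\theta'|\Delta x+\Delta y'|.$$

We now use Minty's change of variables [Mi]. On the partial graph, $x+y\mapsto x-y$ is a well-defined $\theta'$-Lipschitz map. By Kirszbraun's theorem [Ki], it extends to a $\theta'$-Lipschitz map $f:\mathbb R^d\to\mathbb R^d$. Both maps $z\mapsto z\pm f(z)$ are bijections, by the contraction principle. So
$$\phi'\big((z+f(z))/2\big)=(z-f(z))/2$$
defines the required extension.

The maps $\phi,\phi'$ are $K$-bi-Lipschitz and agree on the boundary of each outer ball. This gives the last assertion. ∎

We use the lemma to *reposition* islands. Let $C$ be a $k$-island of diameter at most $\ell_1$, with a base point $z\in C$. Let $r\ge\ell_2$. Suppose $(z+t)/M$ is within $r/M$ of the current image of $z$, which means $\phi(z)$ for an $X$-island and $\phi^{-1}(z)$ for a $Y$-island.

- For an $X$-island, take $x_i=z$ and $T_i(x)=(x+t)/M$.
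- For a $Y$-island, take $x_i=\phi^{-1}(z)$ and $T_i(x)=Mx-t$.

Since $r/M+2\ell_1\le r$, the new map, or respectively its inverse, equals $(\,\cdot+t)/M$ on $N(C,3ML_k)$.

### Descending one scale

Fix a realization in which all $k$-islands are $k$-shapes, for every $k$. Fix any labelling of the flaws. Presence and liveness do not depend on this labelling.

A *$k$-chart* consists of a map $\phi\in\Phi(\theta_k)$ and a family of *pinned* $k$-islands. For each pinned $X$-island $C$ there must be $t\in\mathbb Z^d$ such that $E_k^Y(C+t)$ occurs and
$$\phi(x)=(x+t)/M\quad\text{on }N(C,3ML_k).$$
The symmetric condition is required for pinned $Y$-islands.

A $k$-live $X$-mark is *settled* if it lies in a pinned island, or within distance $L_k$ of $\phi^{-1}(C')$ for a pinned $Y$-island $C'$. Settled $Y$-marks are defined symmetrically.

**Lemma 7.** *Given a $(k+1)$-chart with map $\phi$, there is a $k$-chart with map $\tilde\phi$ such that:*

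*(i) $|\tilde\phi-\phi|\le L_{k+1}$ everywhere. Moreover $\tilde\phi(x)=\phi(x)$, unless there is a $k$-live $X$-mark within $L_{k+1}$ of $x$ or a $k$-live $Y$-mark within $L_{k+1}$ of $\phi(x)$.*

*(ii) Suppose a $k$-live $X$-mark at $x$ is unsettled in the new chart. Then either it was an unsettled $(k+1)$-live mark in the old chart, or the old chart had an unsettled $(k+1)$-live $Y$-mark within $L_{k+1}$ of $\phi(x)$. The symmetric statement also holds.*

*Proof.* We apply Lemma 6 three times. Distances between islands are measured in the domain, with a $Y$-island represented by its preimage under $\phi$.

**Step 1: pass to the parts of pinned islands.** Distinct pinned $(k+1)$-islands are at least $L_{k+1}/K$ apart. For islands of the same field, this follows from the definition of an island. For islands of different fields, it holds because $\phi$ cannot be a dilation by both $M$ and $1/M$ on an open set.

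For each pinned island $D$, with translation $t$, choose an allowed shift $s$ such that $E_{k+1}(D+t;s)$ occurs. If $s\ne0$, then $D$ is a small $k$-shape, and we reposition it to the translation $t+s$, using $r=\ell_2$. The outer balls have radius $\ell_3$. They are disjoint and far from all other pinned islands.

Pin every part of $D$, with translation $t+s$. By condition 1 in the definition of the key, these pins satisfy the requirements of a $k$-chart. By condition 2, every $k$-live mark of the other field within $L_{k+1}$ of $(D+t)/M$ is now settled. In particular, every $k$-live mark that was settled in the old chart is settled now.

**Step 2: identify the islands that need partners.** Choose a base point in each discarded $k$-island. Call a discarded $X$-island $C$ with base point $x$ *free* if both of the following hold:

- $C$ is more than $L_{k+1}/2$ from $\phi^{-1}(D')$ for every $Y$-island $D'$ pinned in the old chart.
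- The old chart has no unsettled $(k+1)$-live $Y$-mark within $\ell_8$ of $\phi(x)$.

Define free $Y$-islands symmetrically. If the first condition fails, Step 1 has settled all marks of $C$. If the second fails, (ii) permits them to stay unsettled. So it remains to pin the free islands.

By the discarding rule and the first condition, every free island is at least $\ell_9/K$ from every island pinned in the old chart. The modifications below take place within $c\ell_7$ of free islands. They therefore preserve everything obtained in Step 1.

*Claim. If $x$ is the base point of a free $X$-island, then no $(k+1)$-live $Y$-mark lies within $\ell_8$ of $\phi(x)$. The symmetric statement also holds.*

Such a mark would be settled in the old chart, by the second condition. It would not lie in a pinned island, by the first. So it would be within $L_{k+1}$ of $\phi(D)$ for some pinned $X$-island $D$. The mark is either $k$-live or of type $k+1$. By condition 2 or 3 of the key of $D$, it is then within $\ell_3$ of $\phi(D)$. Hence
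$$\operatorname{dist}(x,D)\le K(\ell_8+\ell_3)<\ell_9.$$
This contradicts the discarding rule and proves the claim.

**Step 3: separate the free islands of the two fields.** Suppose the current image of a free $X$-base point $x$ is at distance less than $\ell_6$ from a free $Y$-base point $y$. Base points in the same field are more than $\ell_9$ apart, so $y$ is unique. Apply Lemma 6 at all such $x$, with $r=\ell_6$, to move the image of $x$ to a point at distance exactly $\ell_6$ from $y$. The outer balls have radius $\ell_7$ and are disjoint.

Afterwards, the image of every free $X$-base point is at least $\ell_6$ from every free $Y$-base point. All images and preimages have moved by at most $c\ell_7$.

**Step 4: find keys.** Let $C$ be a free $X$-island with base point $x$. Choose $z\in\lceil\ell_3\rceil\mathbb Z^d$ nearest to the current image of $x$. By the claim, no $Y$-mark of type $k+1$ is present at $z$.

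Apply the definition of such marks to the light shape $C-x$. It gives $t\in\mathbb Z^d$ such that $E_k(C+t)$ occurs and $|(x+t)/M-z|\le2\ell_2$. Reposition $C$ to this translation, using $r=\ell_4$, and pin it. Treat all free $X$-islands and $Y$-islands simultaneously. The outer balls have radius $\ell_5$. By Step 3 their centres are at least $\ell_6/K$ apart, so they are disjoint.

The three applications of Lemma 6 increase $\theta$ by at most $72K/\lambda$. We have therefore built a $k$-chart satisfying (ii). The total displacement is at most $c\ell_7$. Every modification is within $c\ell_7$ of a $k$-live $X$-mark or of the preimage of a $k$-live $Y$-mark. This proves (i). ∎

### Proof of Theorem 4

By (B$_k$), the probability that either field has a $k$-live mark in $N(0,L_{k+1})$ is at most $c\lambda_k^{dn}\delta_k$. This is summable. So almost surely there is $k_0$ such that no such mark exists for any $k\ge k_0$.

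For $j>k_0$, start from the $j$-chart consisting of the identity map and no pinned islands. Apply Lemma 7 repeatedly to obtain a $0$-chart with map $\phi^{(j)}$.

By (i), every intermediate map and its inverse are within $2L_j$ of the identity. By (ii), every unsettled flaw is then within $3jL_j$ of a $j$-live mark of one of the fields. Hence all flaws in $N(0,L_{j+1}/2)$ are settled.

Also by (i), the origin stays fixed until level $k_0$ is reached, so $|\phi^{(j)}(0)|\le2L_{k_0}$. By Arzelà–Ascoli, along a subsequence the maps and their inverses converge locally uniformly. The limit $\phi$ belongs to $\Phi(\theta_+)$.

Each $0$-island has only finitely many possible translations along this sequence. By a diagonal argument, we may assume that each is eventually unpinned, or eventually pinned with a fixed translation. Pin the islands of the second kind. This gives (a).

For a given flaw, only finitely many islands can serve to settle it, because the maps are locally uniformly bounded. So (b) also passes to the limit. ∎

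## 6. Applications

### Proof of Theorem 1(a)

Choose $M\in(\kappa,K)$ and $\beta\in(1,(M/\kappa)^d)$. Use a single label. These choices fix $A$ and $L$.

Shrink both random sets by a large integer factor $R$, and let $X_z,Y_z$ be their restrictions to $Q_z$. Call $z$ a flaw of a set if $Q_z$ contains none of its points. The $X$-flaws are independent, each with probability $e^{-I_XR^d}$.

Let $E^Y(C)$ be the following event: $Q_z/M$ contains no point of $Y$ for each $z\in C$, and contains a point of $Y$ for each $z\notin C$ adjacent to $C$. Then (H2) holds with
$$w_X=(1+o(1))\,I_Y(R/M)^d\qquad(R\to\infty).$$
For large $R$ we have $w_X\ge A\log L$ and $\beta w_X\le I_XR^d$. The symmetric statements also hold. Let $\phi$ be given by Theorem 4.

Let $x\in X$, and let $Q_y$ be the cube containing $\phi(x)$. There are three cases.

*If $y$ is not a $Y$-flaw,* then $\phi(x)$ is within $\sqrt d$ of $Y$.

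*If $y$ lies in a pinned $Y$-island,* then $\phi^{-1}(Q_y)=Q_{y+t}/M$ contains no point of $X$. This contradicts $x\in X$.

*Otherwise,* $y$ is within $L$ of $\phi(C)$ for a pinned $X$-island $C$. The cube containing $x$ is not flawed and is at bounded distance from $C$. A shortest lattice path from it to $C$ contains a site $z\notin C$ adjacent to $C$. The cube $\phi(Q_z)=Q_{z+t}/M$ contains a point of $Y$, and this point is at bounded distance from $\phi(x)$.

All the bounds depend only on $d,K,L$. The same argument applies to $\phi^{-1}$. Undoing the scaling proves (a). ∎

### Proof of Theorem 1(b)

A rough isometry has a rough inverse with the same $K$, so assume $I_X\le I_Y$. It suffices to exclude, for each fixed $a$, a $(K,a)$-rough isometry $f$ with $|x_0|,|f(x_0)|\le a$ for some $x_0\in X$.

Let $v_d$ be the volume of the unit ball, and fix $\eta\in(0,1)$. For $T\to\infty$, define $r$ by
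$$I_Xv_dr^d=(d-\eta)\log T.$$
The ball $N(0,T)$ contains $T^{d-o(1)}$ disjoint balls of radius $r+d$. Independently, each has probability $T^{-d+\eta+o(1)}$ of containing exactly one point of $X$, with that point within $d$ of its centre. So, with probability tending to one, we can choose $x\in X$ with $|x|\le T$ and no other point of $X$ at distance less than $r$. We make this choice using $X$ alone.

The point $y=f(x)$ must be *lonely*: no point of $Y$ has distance from $y$ in the interval $(a,r/K-2a)$. Given $y\in Y$, this has probability
$$T^{-(d-\eta)(\kappa/K)^d+o(1)}.$$

Suppose $K<\kappa$. We have $|y|=O(T)$. For small $\eta$, the expected number of lonely points in this range tends to zero.

Suppose $K=1$. Then $\big||y|-|x|\big|\le3a$. Conditionally on $X$, the expected number of lonely points in this shell is at most $T^{d-1-(d-\eta)+o(1)}$, which tends to zero.

In both cases, $f$ exists with probability zero. ∎

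### Proof of Theorem 2

**A percolation estimate.** Partition $\mathbb Z^d$ into *$m$-blocks* $mz+\{0,\dots,m-1\}^d$. For a block $B$, let $B^j$ be the union of the blocks within sup-distance $j$ of $B$, in block units. Measure diameters of open paths and clusters in the sup norm. Call $B$ *good* if both of the following hold:

- Some open path in $B^1$ of diameter at least $m$ meets $B$.
- Any two open paths in $B^2$ of diameter at least $m$ are connected within $B^2$.

For $d\ge2$ and $p>p_c$, there is $\epsilon>0$ such that a block is good with probability at least $1-e^{-\epsilon m}$ for all large $m$. This is the standard supercritical block estimate; see [PP] and [AP, Section 2]. The definition implies:

$(*)$ *If $B$ is good, exactly one cluster of diameter at least $m$ meets $B^1$, and this cluster meets $B$.*

**Checking the hypotheses.** Represent each percolation as $\omega\vee\sigma$, where $\omega,\sigma$ are independent percolations, $\omega$ is supercritical, and both parameters lie in $(0,1)$.

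Take $m$ large, $M=m^{2d}$, $K=2M$ and $\beta=2$. Then $L=(2M)^A$ is polynomial in $m$. Draw each vertex $v$ at the centre of $Q_v/M$, so that $Q_z$ contains one $M$-block. Let $X_z,Y_z$ list the variables $\omega_e,\sigma_e$ for the edges whose lower endpoint is in that block.

Call $z$ a flaw if its $M$-block is not good in $\omega\vee\sigma$. Flaws have bounded range of dependence. So all sites of $S$ are flaws with probability at most $e^{-\epsilon'M|S|}$, for some fixed $\epsilon'>0$. Label a flaw *dead* if its block misses the infinite cluster, and *alive* otherwise.

Regard a pattern $C$ as a set of vertices of the other percolation. For an $m$-block $B$, let $\rho(B)$ be its sup-distance, in block units, from the nearest $m$-block meeting $C$. Let $U$ be the union of the $m$-blocks with $\rho\le3$. The event $E(C)$ requires:

- $\omega_e=\sigma_e=0$ on every edge incident to a dead site of $C$;
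- $\sigma_e=1$ on every other edge with both endpoints in $U$.

Then (H2) holds with $w$ equal to a constant times $m^d=\sqrt M$. For large $m$ we have $w\ge A\log L$, and (H1) holds.

Let $J_y(C)$ be the event that the $M$-block $y$ contains an $m$-block with $\rho\ge3$ that is not good in $\omega$. It uses no coordinates used by $E(C)$. Its probability is at most $M^de^{-\epsilon m}\le L^{-2d}$. So Theorem 4 applies and gives a map $\phi$.

**Following an open path.** Let $x\in\mathcal C_X$. Choose an infinite self-avoiding open path $\pi$ from $x$, drawn as a polygonal curve. We show that $\phi(x)$ is within $\sqrt d$ of $\mathcal C_Y$.

Stop the curve $\phi(\pi)$ when it first meets the closed cube of a pinned $Y$-flaw $y$. Such a flaw must be alive. Otherwise $\phi^{-1}(Q_y)=Q_{y+t}/M$ would be the cube of an isolated vertex, whose closure $\pi$ cannot meet.

For a pinned $X$-island $C$ with translation $t$, put $Z(C)=N(\phi(C),5L/4)$. By Theorem 4(a), the larger sets $N(\phi(C),3L)$ are pairwise disjoint. They contain no pinned $Y$-flaws, since $\phi$ cannot be a dilation by both $M$ and $1/M$ on an open set.

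*Claim. For every arc of $\phi(\pi)$ in $Z(C)$, a single $Y$-cluster meets all the $m$-blocks through which the arc passes.*

The arc passes through the small cubes $Q_v/M$, where $v=z+t$ and $Q_z$ runs through cubes visited by $\pi$. These vertices $v$ form a lattice path that avoids the dead sites of $C+t$. Use $\rho$ for the pattern $C+t$. To such a vertex $v$, in an $m$-block $B$, assign a $Y$-cluster as follows.

- If $\rho(B)\le3$, take the cluster of $v$.
- If $\rho(B)\ge3$, then $B$ is good in $\omega$, because $Y$ accepts $C+t$. Take the cluster containing all $\omega$-open paths in $B^2$ of diameter at least $m$.

When $\rho(B)=3$, all edges in $B$ are open, so the two rules agree. Consecutive vertices receive the same cluster: either both have $\rho\le3$ and the edge between them is open, or both have $\rho\ge3$ and goodness connects the relevant paths. The assigned cluster always meets $B$. This proves the claim.

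Now consider the maximal arcs of the stopped curve that lie in some $Z(C)$ and visit a flawed cube. By Theorem 4(b), outside these arcs the curve visits only good $M$-blocks before it stops. Along each such stretch, the cluster given by $(*)$ at scale $M$ does not change.

Each of the maximal arcs ends on $\partial Z(C)$ and has diameter at least $L/5$. It ends in a good $M$-block. It also begins in one, unless it begins at $\phi(x)$. The cluster supplied by the claim therefore has lattice diameter at least $M$. By $(*)$, it is the cluster associated with those good end blocks.

Thus a single $Y$-cluster $\Gamma$ follows the whole stopped curve and passes within $\sqrt d$ of $\phi(x)$. If the curve never stops, $\Gamma$ is infinite, so $\Gamma=\mathcal C_Y$. If it stops at a positive time, $\mathcal C_Y$ meets the alive block at which it stops, and $(*)$ again gives $\Gamma=\mathcal C_Y$. If it stops at time zero, $\phi(x)$ already lies in the closed cube of an alive flaw.

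Hence $\operatorname{dist}(\phi(x),\mathcal C_Y)\le\sqrt d$. The symmetric argument and rescaling complete the proof. ∎

### Proof of Theorem 3

Take $M=2$, $K=3$ and $\beta=2$, and use the letters as labels. Place the letter $X_v$ at $v/2$ and the letter $Y_v$ at $v/R$, for a large integer $R$. Group the letters by unit cubes. Put $q=\lceil(6\sqrt d+1)^d\rceil$.

There are no $X$-flaws, and $E^Y(C)$ is the sure event. Call $y$ a $Y$-flaw unless the letters in $Q_y$, read in lexicographic order, contain every word of length $q$ as a subsequence. Label a flaw by the first letter in its cube. Let $E^X(C)$ be the event that the letter $X_v$ equals the label of $v$ for all $v\in C$.

Then (H2) holds for a fixed large $w$. The $Y$-flaws are independent, with probability tending to zero as $R\to\infty$. So Theorem 4 applies for large $R$.

Assign $v$ to the unit cube containing $\phi(v/2)$. Since $\phi$ is $3$-bi-Lipschitz, each cube receives at most $q$ sites. In a cube that is not flawed, send these sites, in lexicographic order, to distinct positions carrying the required letters.

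Every $Y$-flaw $y$ is pinned, because there are no $X$-islands. Its cube receives exactly one site, namely $v=y+t$, and $X_v$ is the label of $y$. Send $v$ to the first position of the cube.

The resulting map $\psi$ is injective, matches letters, and satisfies $|\psi(v)-R\phi(v/2)|\le R\sqrt d$. It is therefore bi-Lipschitz, with a deterministic constant. For $d=1$ it is increasing. ∎

For $d=1$, some value of $\psi(0)$ is attainable with positive probability. Translating $Y$ gives $\psi(0)=0$ with positive probability, which is the formulation in [GLR].
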